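\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bd}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\LCl}{L^{\mathrm{Cl}}}
\newcommand{\LCh}{L^{\mathrm{Ch}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Mutations in families and Lagrangian knots]{Mutations in families \\ and Lagrangian knots in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 7$ we construct infinitely many closed Lagrangian submanifolds of $\R^{2n}$ which are isotopic through totally real submanifolds, but no two of which are isotopic through Lagrangian ones. When $n=9$ they can be taken diffeomorphic to $S^1\times S^2\times S^3\times S^3$.

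The examples are mutations of a single Lagrangian, performed fibrewise over isotropic submanifolds. They are told apart by a wall-crossing formula for refinements of the disk potential.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed Lagrangian submanifold $L$ of the standard symplectic vector space $\R^{2n}=\C^n$. The \emph{Lagrangian knot problem} \cite{EP,PS} asks which submanifolds can be reached from $L$ by an isotopy through embedded Lagrangians. Some obstructions come from differential topology: the smooth isotopy class, the Maslov class, and the homotopy class of the Gauss map. To set these aside, call two Lagrangian submanifolds \emph{formally isotopic} if they are isotopic through totally real submanifolds. Such an isotopy preserves all of the invariants just listed.

The question is then whether a formal isotopy class in $\R^{2n}$ contains only one Lagrangian isotopy class, or at least only finitely many. All Lagrangian tori in $\R^4$ are Lagrangian isotopic \cite{DGI}. Our main result is that in high dimensions even finiteness fails.

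\begin{theorem}[Infinitely many Lagrangian knots]
\label{th:main}
For every $n\ge 7$ there are closed connected Lagrangian submanifolds $L_0,L_1,L_2,\ldots\subset\R^{2n}$ with the following properties.
\begin{enumerate}
\item They have $H_1(L_j,\Z)\cong\Z$ and minimal Maslov number~$2$, and they are monotone with the same monotonicity constant.
\item They are pairwise formally isotopic. In fact, for every $\epsilon>0$, any two are joined by an isotopy of submanifolds whose tangent vectors satisfy $|\omega(v,w)|\le\epsilon|v||w|$.
\item No two of them are Lagrangian isotopic.
\end{enumerate}
Property (3) persists when the $L_j$ are shrunk into a Darboux ball of any closed symplectic $2n$-manifold $M$ with $\omega|_{\pi_2(M)}=0$.
\end{theorem}

These Lagrangians have non-abelian fundamental group, and the proof makes use of it. A second construction shows that the phenomenon also occurs for a product of spheres.

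\begin{theorem}
\label{th:spheres}
For $n=9$, the Lagrangians in Theorem~\ref{th:main} can be chosen diffeomorphic to $S^1\times S^2\times S^3\times S^3$.
\end{theorem}

The simplest instance of our construction gives a knotted pair in a lower dimension.

\begin{theorem}
\label{th:R8}
There are two Lagrangian submanifolds of $\R^8$, diffeomorphic to $S^1\times S^3$, which satisfy (1)--(3) of Theorem~\ref{th:main}.
\end{theorem}

The method comes from the work of Pascaleff and Tonkonog \cite{PT}. A \emph{mutation} exchanges a Chekanov-type torus for a Clifford-type torus inside a local model, and changes the disk potential by the \emph{wall-crossing} substitution
\begin{equation}
\label{eq:wc}
z\mapsto z(1+t),
\end{equation}
where $t$ is the vanishing cycle. Mutation of tori does not create Lagrangian knots: one can pass from one torus to the other by temporarily giving the loop $t$ a non-zero area. We perform the mutation in a family in which $t$ is the fibre of a non-trivial circle bundle, and is null-homologous in the total space. The area of $t$ is then forced to vanish. The isotopy between the two sides survives only as a totally real one, while the factor $1+t$ becomes an invariant of Lagrangian isotopy.

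To state this, let $K$ be a closed connected spin $(n-1)$-manifold with $H_1(K,\Z)=0$, carrying a free circle action $t$. Let $B=K/S^1$, and let $\ell\to B$ be the associated complex line bundle. Here and below, $M$ is either $\R^{2n}$ or a closed symplectic $2n$-manifold with $\omega|_{\pi_2(M)}=0$. In section~\ref{sec:disks} we recall two invariants that count Maslov index~2 disks: a potential $W_L$ which records the free homotopy classes of their boundaries, and an operator $D_L\colon H_*(L)\to H_{*+1}(L)$. We denote a circle action and the homotopy class of its orbits by the same letter, and write $S_\sigma$ for the operator that sweeps a cycle around by the action $\sigma$.

\begin{theorem}[Wall-crossing formula in families]
\label{th:wc}
Suppose $B$ is embedded in a Darboux ball of $M$ as an isotropic submanifold with symplectic normal bundle $\ell\oplus\ell^{-1}$. Then any neighbourhood of $B$ contains two formally isotopic Lagrangians $\LCh$ and $\LCl$, both diffeomorphic to $K\times S^1$, such that
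$$
W_{\LCh}=\pm z,\qquad
W_{\LCl}=\pm z(1+\varsigma t),\qquad
D_{\LCl}=\pm(S_z+\varsigma S_{zt}).
$$
Here $z$ is the rotation of the factor $S^1$, and $\varsigma=1$ if $B$ is spin, $\varsigma=-1$ otherwise.
\end{theorem}

The Lagrangian $\LCh$ is a thin tube around an isotropic copy of $K$. It obeys an $h$-principle and forgets the circle action, whereas its mutation $\LCl$ remembers it. Theorems~\ref{th:main} and~\ref{th:spheres} follow once we find infinitely many different circle actions that produce the same tube.

\subsection{Remarks on Theorem \ref{th:main}}

\begin{remark}
The theorem is about submanifolds, so the $L_j$ remain distinct under all reparametrisations. For $j\ge1$ their ordinary disk potentials agree up to sign: they equal $\pm2z$ in the proof of Theorem~\ref{th:main}, and vanish in the proof of Theorem~\ref{th:spheres}.
\end{remark}

\begin{remark}
The condition $H_1(L,\Z)\cong\Z$ is essential to our invariance argument, so we say nothing about tori. We also leave open whether infinite families exist when $3\le n\le 6$.
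\end{remark}

\subsection{Context: Lagrangian knots}
Up to \emph{Hamiltonian} isotopy, exotic Lagrangians in $\R^{2n}$ are abundant. The first ones were Chekanov's tori \cite{Ch}, which Eliashberg and Polterovich detected by counting disks \cite{EP}. Infinite families of tori are due to Auroux \cite{Au15} and Brendel \cite{Br}. The invariants used in these papers are not preserved by general Lagrangian isotopies.

Up to \emph{Lagrangian} isotopy much less is known in $\R^{2n}$. Borrelli \cite{Bo} and Dimitroglou Rizell and Evans \cite{DE} found Lagrangian embeddings distinguished by their smooth isotopy class. Oganesyan \cite{Og} found smoothly isotopic Lagrangians distinguished by their minimal Maslov numbers; the same invariant is used by Brendel and Piccirilli \cite{BP}. All of these obstructions are formal. When $b_1(L)=1$ there is also a rigid obstruction with two values, the sign of the area class, because this class never vanishes \cite{Gr85}. Both signs of area relative to Maslov index occur \cite{EEMS}. Our examples agree in this respect too.

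Non-formal knotting is known in other ambient manifolds, whose topology is used to detect it. Seidel's spheres \cite{Se} form an infinite family in a Milnor fibre, and the recent counterexample to the nearby Lagrangian conjecture \cite{OAI} lives in a cotangent bundle. To our knowledge, Theorem~\ref{th:main} gives the first formal isotopy class in $\R^{2n}$ known to contain infinitely many Lagrangian isotopy classes of submanifolds.

\subsection{Context: mutations and wall-crossing}
The local picture behind (\ref{eq:wc}) goes back to \cite{EP} and Auroux \cite{Au07}. Its use as an operation that can be carried out in any ambient manifold is taken from \cite{PT}. The formula in \cite{PT} concerns Laurent polynomials on $H_1(L)$, where our $t$ is trivial, so we prove the required refinement directly. The refined invariants are not new. Sorting disks by the homotopy class of their boundary is an idea of Fukaya \cite{Fu} and Damian \cite{Da}, and $D_L$ is the first differential of Oh's spectral sequence \cite{Oh,BC}. Our model neighbourhood uses Sternberg's minimal coupling \cite{St}. Tubes are a variant of the product construction of Audin, Lalonde and Polterovich \cite{ALP}, and other non-toral relatives of the Chekanov torus appear in \cite{OU}.

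\subsection{Outline of the paper}
Section~\ref{sec:disks} defines $W_L$ and $D_L$ and shows that they are invariant under Lagrangian isotopy. Section~\ref{sec:families} introduces mutation in families and proves Theorem~\ref{th:wc}. Section~\ref{sec:twist} explains how to change the circle action without changing the tube. Section~\ref{sec:applications} proves Theorems~\ref{th:main}, \ref{th:spheres} and~\ref{th:R8}.

\section{Disk counts and Lagrangian isotopy}
\label{sec:disks}

Almost complex structures are always $\omega$-tame, and standard at infinity when $M=\R^{2n}$. Homology has integer coefficients.

\subsection{Potentials}
Let $L\subset M$ be a closed connected Lagrangian all of whose loops are contractible in $M$. Since $\omega$ vanishes on $\pi_2(M)$, the area of a disk with boundary on $L$ depends only on its boundary. This defines a homomorphism $\pi_1(L)\to\R$, and hence a homomorphism $a_L\colon H_1(L)\to\R$.

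\begin{definition}
Such an $L$ is \emph{admissible} if it is orientable and spin, $H_1(L)\cong\Z$, and $a_L\ne0$. We write $A>0$ for the generator of the image of $a_L$.
\end{definition}

Let $\widetilde\cM$ be the space of $J$-holomorphic maps $(\mathbb D,\bd\mathbb D)\to(M,L)$ of area $A$ and Maslov index~2. Every non-constant holomorphic disk has area at least $A$, and there are no non-constant holomorphic spheres. So no bubbling occurs in $\widetilde\cM$, and by Lazzarini's decomposition theorem \cite{La} all its elements are simple. A generic $J$ is therefore regular. For regular $J$ and $k=1,2$, the space
$$
\cM_k=\big(\widetilde\cM\times(\bd\mathbb D)^k\big)/\mathrm{Aut}(\mathbb D)
$$
is a closed manifold of dimension $n+k-1$; here the marked points are allowed to coincide. It is oriented by an orientation and a spin structure on $L$ \cite[Section~8.1]{FOOO}, and has evaluation maps $\ev_i\colon\cM_k\to L$.

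\begin{definition}
For a conjugacy class $c$ in $\pi_1(L)$, let $\cM_1^c\subset\cM_1$ consist of the disks with boundary in $c$. Set
$$
W_L=\sum_c\deg(\ev_1|_{\cM_1^c})\cdot c,\qquad
D_L=(\ev_2)_*\circ\ev_1^{!}\colon H_j(L)\to H_{j+1}(L).
$$
The second formula uses $\cM_2$. Equivalently, $D_L$ is the correspondence given by the class $(\ev_1,\ev_2)_*[\cM_2]\in H_{n+1}(L\times L)$.
\end{definition}

There are two spin structures on $L$. They differ on the boundary of every disk in $\widetilde\cM$, so they give opposite orientations. Thus $W_L$ and $D_L$ depend on the orientation data only up to sign.

\begin{example}
\label{ex:sweep}
For a circle action $\sigma\colon S^1\times L\to L$, put $S_\sigma(c)=\sigma_*([S^1]\times c)$. If $\sigma$ and $\sigma'$ commute, then $S_{\sigma\sigma'}=S_\sigma+S_{\sigma'}$. Suppose that $\ev_1$ maps a component of $\cM_1$ diffeomorphically onto $L$ with degree $\varepsilon=\pm1$, and that the boundaries of its disks are the oriented orbits of a free action $\sigma$. The corresponding component of $\cM_2$ is $S^1\times L$, with $\ev_2=\sigma$. It contributes $\varepsilon\sigma$ to $W_L$ and $\varepsilon S_\sigma$ to $D_L$. In the latter we suppress a sign that depends only on dimensions.
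\end{example}

\subsection{Invariance}

\begin{proposition}[Invariance under Lagrangian isotopy]
\label{prop:inv}
The invariants $W_L$ and $D_L$ do not depend on the regular $J$. Let $L_s$, $s\in[0,1]$, be a Lagrangian isotopy such that $L_0$ is admissible and at least one of $W_{L_0}$, $D_{L_0}$ is non-zero. Then $L_1$ is admissible, and the diffeomorphism $L_0\to L_1$ induced by the isotopy carries $W_{L_0}$ to $\pm W_{L_1}$ and $D_{L_0}$ to $\pm D_{L_1}$.
\end{proposition}

\begin{proof}
Transport the positive generator of $H_1(L_0)$ along the isotopy, and let $A(s)$ be its area. This function is continuous. Suppose it is positive on $[0,s_1]$. For each $s$ in this interval, $A(s)$ is the smallest possible area of a non-constant disk on $L_s$. The compactness and transversality arguments above therefore apply to the parametrised moduli spaces of $(L_s,J_s)$, for a generic path $J_s$ with regular endpoints. These spaces are compact oriented cobordisms on which the free homotopy class of the boundary is locally constant. So the invariants at $0$ and $s_1$ agree. Taking the isotopy to be constant gives independence of $J$.

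It remains to show that $A(s)$ stays positive. Suppose that $s_0$ is its first zero, and fix any $J$. For $s<s_0$ the invariants of $L_s$ are non-zero, so $L_s$ bounds a $J$-holomorphic disk of area $A(s)$; otherwise $J$ would be regular with empty moduli space. But the areas of non-constant $J$-holomorphic disks on a compact family of Lagrangians have a positive lower bound. This contradicts $A(s)\to0$.
\end{proof}

\section{Mutations in families}
\label{sec:families}

Throughout this section $K$, $t$, $B$ and $\ell$ are as in Theorem~\ref{th:wc}, and $\pi\colon K\to B$ is the quotient map.

\subsection{The model neighbourhood}
Let the circle act on $\C^2$ by $(x,y)\mapsto(e^{i\theta}x,e^{-i\theta}y)$. Write $\lambda_0$ for the radial primitive of the standard form $\omega_0$. Its value on the generator of the action is
$$
\mu=\tfrac12(|x|^2-|y|^2).
$$
Choose a connection form $\alpha$ on $K$, with curvature $F\in\Omega^2(B)$. Let $\hat K$ be the pullback of $K$ to $T^*B$, and let
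$$
p\colon E=\hat K\times_{S^1}\C^2\to T^*B
$$
be the associated bundle, which is the pullback of $\ell\oplus\ell^{-1}$. If $\lambda_B$ is the canonical form on $T^*B$, then $\lambda_B+\lambda_0+\mu\alpha$ descends to $E$. Denote its differential by $\omega_E$. The horizontal and vertical spaces are $\omega_E$-orthogonal, and
\begin{equation}
\label{eq:form}
\omega_E|_{\mathrm{vertical}}=\omega_0,\qquad
\omega_E|_{\mathrm{horizontal}}=d\lambda_B+\mu F.
\end{equation}
So $\omega_E$ is symplectic near the zero section $B\subset E$, which is isotropic with symplectic normal bundle $\ell\oplus\ell^{-1}$. By Weinstein's isotropic neighbourhood theorem \cite{We}, a small compact neighbourhood $U$ of $B$ in $E$ is identified with a neighbourhood of $B$ in $M$. We take it to lie in the given Darboux ball. All submanifolds below are chosen small enough to lie in $U$.

The map $(\mu,xy)\colon\C^2\setminus0\to(\R\times\C)\setminus0$ is the quotient by the circle. Let $\gamma\subset\C$ be a simple closed curve and $m\in\R$, with $0\notin\gamma$ if $m=0$. Then
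$$
T_{\gamma,m}=\{xy\in\gamma,\ \mu=m\}\subset\C^2
$$
is an invariant Lagrangian torus. Placing it in every fibre over $B$, we obtain
$$
L_{\gamma,m}=K\times_{S^1}T_{\gamma,m}\subset E.
$$
For $m\ge0$ we have $x\neq0$ on $T_{\gamma,m}$, and $(x/|x|,\,xy)$ identifies $L_{\gamma,m}$ with $K\times\gamma$. By (\ref{eq:form}),
\begin{equation}
\label{eq:defect}
\omega_E|_{L_{\gamma,m}}=m\cdot p^*F.
\end{equation}

\begin{definition}
The Lagrangian $L_{\gamma,0}$ is of \emph{Clifford type}, denoted $\LCl$, if $\gamma$ is a circle $\{|w|=\rho^2\}$. It is of \emph{Chekanov type}, denoted $\LCh$, if $\gamma$ bounds a disk in $\C\setminus0$. We call $\LCl$ the \emph{mutation} of $\LCh$ along the circle action~$t$.
\end{definition}

In each fibre these are the two tori exchanged by the mutation of \cite{PT}. The Lagrangian isotopy class of $\LCl$ does not depend on the small radius $\rho$.

\begin{lemma}[Mutation is a formal isotopy]
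\label{lem:formal}
Fix a metric on $M$. For every $\epsilon>0$, the Lagrangians $\LCl$ and $\LCh$ are isotopic through submanifolds on which $|\omega(v,w)|\le\epsilon|v||w|$. In particular, they are formally isotopic.
\end{lemma}

\begin{proof}
Increase $m$ from $0$ to a small $m_0>0$, move one curve $\gamma$ to the other through simple closed curves, and decrease $m$ back to $0$. By (\ref{eq:defect}), the inequality holds throughout with $\epsilon=Cm_0$, where $C$ bounds $p^*F$ on $U$. For a compatible metric and $\epsilon<1$, a subspace satisfying the inequality contains no complex line.
\end{proof}

\subsection{Tubes}
Suppose $K$ is embedded in $M$ as an isotropic submanifold with trivial symplectic normal line bundle. It has a Weinstein neighbourhood modelled on a neighbourhood of $K\times0$ in $T^*K\times\C$. A \emph{tube} around $K$ is a Lagrangian $K\times\gamma$ in such a chart, where $\gamma\subset\C$ is a small simple closed curve.

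Because $H^1(K)=0$, the trivialisation of the normal bundle is unique up to homotopy. The neighbourhood theorem holds with parameters. Therefore \emph{the Lagrangian isotopy class of a tube depends only on the isotropic isotopy class of~$K$}.

\begin{lemma}
\label{lem:tube}
For small $r>0$, let $K_r\cong K$ be the isotropic submanifold $K\times_{S^1}\{xy=r^2,\ \mu=0\}$ of $U$. Then $\LCh$ is Lagrangian isotopic to a tube around~$K_r$.
\end{lemma}

\begin{proof}
Let $\Delta\subset\C\setminus0$ be a small disk around $r^2$. Moving $\gamma$ within $\C\setminus0$ is a Lagrangian isotopy, so we may assume $\gamma\subset\Delta$. Consider
$$
Z=K\times_{S^1}\{xy\in\Delta,\ \mu=0\}\cong K\times\Delta.
$$
By (\ref{eq:form}), $\omega_E|_Z$ is the pullback of an area form on $\Delta$, namely the reduced form. So $Z$ is coisotropic, and carries the same 2-form as $K\times\Delta\subset T^*K\times\C$ for a suitable symplectic coordinate on $\Delta$. By the coisotropic neighbourhood theorem \cite{Go}, this identification extends to a chart, in which $\LCh=K\times\gamma$.
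\end{proof}

\subsection{Locality of small disks}
The fibre of $\LCl$ over a point of $B$ is the torus $T=\{|x|=|y|=\rho\}$. Under the identification $\LCl=K\times S^1$, rotation of $y$ is the action $z$, and rotation of $x$ is the action $zt$. Both coordinate disks have area $\pi\rho^2$ and Maslov index~2. Since $H_1(K)=0$, the Lagrangian $\LCl$ is admissible, with $A=\pi\rho^2$.

Choose a compatible almost complex structure $J_B$ on $T^*B$. Define $J$ on $E$ to be the horizontal lift of $J_B$ on horizontal spaces, and multiplication by $i$ on vertical spaces. Then $p$ is holomorphic. By (\ref{eq:form}), $J$ is tame on $U$ if $U$ is small. Extend it to a tame structure on $M$.

\begin{lemma}[Locality]
\label{lem:local}
For small $\rho$, the $J$-holomorphic disks of area $\pi\rho^2$ on $\LCl$ are, up to reparametrisation, the coordinate disks
$$
\{|x|\le\rho,\ y=\mathrm{const}\},\qquad\{x=\mathrm{const},\ |y|\le\rho\}
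$$
in the fibres of $p$ over $B$. All of them are regular.
\end{lemma}

\begin{proof}
As $\rho\to0$, the Lagrangian $\LCl$ converges to $B$. A disk that leaves $U$ passes through a point at a definite distance from $\LCl$. By the monotonicity lemma, its area is bounded below independently of $\rho$. So for small $\rho$, a disk $u$ of area $\pi\rho^2$ stays in $U$.

Now $p\circ u$ is a $J_B$-holomorphic disk in $T^*B$ with boundary on the zero section. It has zero area, so it is a constant $b\in B$. Hence $u$ is a holomorphic disk in $(\C^2,T)$. Its coordinates are Blaschke products of total degree one, as claimed.

Since $p$ is holomorphic, the linearised operator of $u$ is an extension of two operators. The operator on vertical sections is that of a coordinate disk in $(\C^2,T)$. The quotient operator is that of the constant map $b$, which is the standard $\bar\bd$ on the trivial pair $(T_bB\otimes\C,T_bB)$. Both are surjective.
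\end{proof}

Thus $\cM_1$ has two components, each mapped diffeomorphically onto $\LCl$. Their boundaries are the orbits of $z$ and of $zt$. Let $\varepsilon_z,\varepsilon_{zt}\in\{\pm1\}$ be the two degrees.

\begin{lemma}[Signs]
\label{lem:signs}
We have $\varepsilon_z=\varepsilon_{zt}$ if and only if $B$ is spin.
\end{lemma}

\begin{proof}
Along the fibre $T$ over $b$, the tangent bundle of $\LCl$ is the sum of the tangent bundle of $T$ and the constant space $T_bB$. So the spin structure of $\LCl$ induces a spin structure $s$ on $T$. The extension in the previous proof identifies the determinant line of a disk with the tensor product of the vertical determinant line and $\det T_bB$. The spin orientation is defined by trivialising the boundary condition, so it respects this splitting. Up to a common sign, $\varepsilon_z$ and $\varepsilon_{zt}$ are therefore the degrees computed for $T\subset\C^2$ with the spin structure $s$.

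Let $s_0$ be the spin structure given by the translation-invariant framing of $T$. For $s_0$ the two degrees are equal \cite{Cho}; indeed, the map $(x,y)\mapsto(y,x)$ preserves $s_0$ and exchanges the two families. Changing the spin structure along the boundary of a disk reverses the sign of that disk \cite{Cho,FOOO}. The two boundaries differ by $t$. Hence $\varepsilon_z=\varepsilon_{zt}$ if and only if $s$ and $s_0$ agree along $t$. This says exactly that the circle action $t$ lifts to the spin bundle of $\LCl$.

If the action lifts, the spin structure descends to $\LCl/t=B\times S^1$, so $B$ is spin. Conversely, if $B$ is spin, the action lifts to a spin structure pulled back from $B\times S^1$. Since $t$ is null-homologous in $\LCl$, both spin structures of $\LCl$ agree along it.
\end{proof}

\subsection{Proof of wall-crossing}

\begin{proof}[Proof of Theorem~\ref{th:wc}]
Take $\rho$ small. Lemma~\ref{lem:formal} gives the formal isotopy. The formulas for $W_{\LCl}$ and $D_{\LCl}$ follow from Lemmas~\ref{lem:local} and~\ref{lem:signs} and Example~\ref{ex:sweep}.

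Next, apply the proof of Lemma~\ref{lem:local} to the projection $T^*K\times\C\to T^*K$ and a thin round tube. It shows that the disks of minimal area are the disks in the fibres $\{\mathrm{pt}\}\times\C$, and that they are regular. So the tube has potential $\pm z$. By Lemma~\ref{lem:tube} and Proposition~\ref{prop:inv}, so does $\LCh$.
\end{proof}

\section{Many mutations of one tube}
\label{sec:twist}

In this section $M=\R^{2n}=\C^n$.

\subsection{Gauss classes}
The \emph{Gauss class} of an isotropic embedding $V\to\C^n$ is the homotopy class of its complexified differential, which is a complex monomorphism $TV\otimes\C\to\C^n$. The cokernel of this monomorphism is the symplectic normal bundle. We use the following $h$-principle of Gromov \cite{Gr86}; see also \cite[Section~12.4]{EM}.

\begin{theorem}[Subcritical isotropic embeddings]
\label{th:h}
Let $V$ be a closed manifold with $\dim V<n$. Every homotopy class of complex monomorphisms $TV\otimes\C\to\C^n$ is the Gauss class of an isotropic embedding. Two isotropic embeddings with the same Gauss class are isotopic through isotropic embeddings.\qed
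\end{theorem}

The general statement also involves a smooth embedding and a homotopy of its differential through real monomorphisms. These carry no information here: all embeddings $V\to\R^{2n}$ are isotopic, and the Stiefel manifold of $(\dim V)$-frames in $\R^{2n}$ is $(\dim V+1)$-connected.

Suppose now that we are given a trivialisation
\begin{equation}
\label{eq:Phi}
\Phi\colon (TB\otimes\C)\oplus\ell\oplus\ell^{-1}\to\C^n.
\end{equation}
Apply Theorem~\ref{th:h} to the restriction of $\Phi$ to the first summand, and use $\Phi$ to identify the normal bundle with $\ell\oplus\ell^{-1}$. This gives a symplectic embedding $U\to\C^n$ whose differential along $B$ is homotopic to $\Phi$. We obtain Lagrangians $\LCh,\LCl\subset\R^{2n}$.

The bundles $\pi^*\ell^{\pm1}$ over $K$ are tautologically trivial. In this trivialisation, the orbit direction of the submanifold $K_r$ of Lemma~\ref{lem:tube} is the constant vector $r(i,-i)$. Write $TK=\pi^*TB\oplus\R$ using the connection. The Gauss class of $K_r$ is then represented by the composition
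\begin{equation}
\label{eq:gauss}
TK\otimes\C=\pi^*(TB\otimes\C)\oplus\C
\xrightarrow{\ \mathrm{id}\oplus(i,-i)\ }
\pi^*\big((TB\otimes\C)\oplus\ell\oplus\ell^{-1}\big)
\xrightarrow{\ \Phi\ }\C^n.
\end{equation}

\subsection{Twisting by principal bundles}
Fix a closed connected manifold $X$ and a principal circle bundle $Y\to X$, with associated line bundle $\ell_X$. Assume that there is a trivialisation
\begin{equation}
\label{eq:PhiX}
\Phi_X\colon(TX\otimes\C)\oplus\ell_X\oplus\ell_X^{-1}\to\C^{\dim X+2},
\end{equation}
and fix one. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and put $n=\dim X+\dim G+2$.

For a principal $G$-bundle $P\to X$, set
$$
B_P=P,\qquad K_P=P\times_XY.
$$
The manifold $K_P$ is a circle bundle over $B_P$, and also a principal $G$-bundle over $Y$. A connection on $P$ splits $TB_P$ into the pullback of $TX$ and the trivial bundle $\mathfrak g$. So $\Phi_X$, together with a fixed basis of $\mathfrak g$, gives a trivialisation (\ref{eq:Phi}). When $K_P$ is spin and $H_1(K_P)=0$, we denote the resulting Lagrangians by $\LCh_P,\LCl_P\subset\R^{2n}$.

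\begin{proposition}[Twisting does not change the tube]
\label{prop:twist}
Suppose that $P$ and $P'$ have isomorphic pullbacks to $Y$. Then $\LCh_P$ and $\LCh_{P'}$ are Lagrangian isotopic. Consequently, $\LCl_P$ and $\LCl_{P'}$ are formally isotopic, in the strong sense of Theorem~\ref{th:main}(2).
\end{proposition}

\begin{proof}
Let $\Psi\colon TY\otimes\C\to\C^{\dim X+2}$ be the monomorphism obtained by applying (\ref{eq:gauss}) to $Y\to X$ and $\Phi_X$. Split $TK_P$ into the pullback of $TY$ and $\mathfrak g$. By (\ref{eq:gauss}), the Gauss class of the isotropic copy of $K_P$ is $\Psi\oplus\mathrm{id}_{\mathfrak g\otimes\C}$. This class does not depend on the splitting, as splittings form an affine space.

An isomorphism $K_P\to K_{P'}$ of principal $G$-bundles over $Y$ commutes with the projections to $Y$ and preserves the fundamental vector fields. So it identifies the two Gauss classes. By Theorem~\ref{th:h} the two isotropic submanifolds are isotropically isotopic, and so their tubes are Lagrangian isotopic. Now apply Lemmas~\ref{lem:tube} and~\ref{lem:formal}.
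\end{proof}

The isomorphism $K_P\to K_{P'}$ need not respect the circle actions, and this is the freedom that we use next.

\section{Lagrangian knots}
\label{sec:applications}

We begin with two observations common to all three proofs. First, $H_1(K\times S^1)$ is generated by $z$, which has Maslov index~2 and positive area on both $\LCh$ and $\LCl$. So these Lagrangians are monotone in $\R^{2n}$. Dilation is a Lagrangian isotopy, and after dilating we may assume that they all have the same monotonicity constant. This gives property (1).

Second, dilation moves $U$ into a Darboux ball of any $M$. This multiplies $\omega_E$ by a positive constant, which affects nothing in section~\ref{sec:families}. So Theorem~\ref{th:wc} gives the same invariants in $M$ as in $\R^{2n}$, and the proofs of property (3) below apply in $M$ as well.

\subsection{A knotted pair in $\R^8$}

\begin{proof}[Proof of Theorem~\ref{th:R8}]
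Let $K=S^3$ with the Hopf action, so that $B=S^2$ and $n=4$. The bundle in (\ref{eq:Phi}) has $c_1=0$, so it is trivial. The Lagrangians $\LCh$ and $\LCl$ satisfy (2) by Lemma~\ref{lem:formal}. Since $B$ is spin and $t$ is null-homotopic, Theorem~\ref{th:wc} gives
$$
W_{\LCh}=\pm z,\qquad W_{\LCl}=\pm2z.
$$
Property (3) follows from Proposition~\ref{prop:inv}.
\end{proof}

\subsection{Infinite families in all dimensions $n\ge7$}
Let $\Lambda$ be the fundamental group of the Brieskorn homology sphere $\Sigma(2,3,7)$. It is perfect, and its centre is infinite cyclic \cite{Mi}. Let $h$ be a generator of the centre. The quotient $\Gamma=\Lambda/\langle h\rangle$ is the $(2,3,7)$ triangle group.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $d=n-3\ge4$. Embed a finite 2-complex with fundamental group $\Gamma$ in $\R^{d+1}$, and let $X_0$ be the boundary of a smooth regular neighbourhood. Then
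$$
X=X_0\,\#\,(S^2\times S^{d-2})
$$
is a closed stably parallelisable $d$-manifold with $\pi_1(X)=\Gamma$. We use two classes in $H^2(X)$:
\begin{itemize}
\item $e$, the pullback of a generator under $X\to S^2\times S^{d-2}\to S^2$. It takes the value $1$ on a sphere.
\item $f$, the pullback of the class in $H^2(\Gamma)$ of the central extension $\Lambda\to\Gamma$. It vanishes on all spheres.
\end{itemize}
Let $Y\to X$ have Euler class $e$. The bundle $\ell_X\oplus\ell_X^{-1}$ is trivial, being pulled back from a bundle on $S^2$ with $c_1=0$. The bundle $TX\otimes\C$ is stably trivial and has rank $d$, so it is trivial too. Thus (\ref{eq:PhiX}) exists.

Take $G=S^1$. For $q\ge0$, let $P_q\to X$ be the circle bundle with Euler class $f+qe$, and write $K_q=K_{P_q}$. Since $e$ pulls back to zero on $Y$, the $K_q$ are all isomorphic as principal $G$-bundles over $Y$. They are stably parallelisable, and hence spin.

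We now compute fundamental groups. The manifold $K_q$ is a principal 2-torus bundle over $X$ with Euler classes $(e,f+qe)$. Let $t_q\in\pi_1(K_q)$ be the orbit of the first circle, which is the one used for mutation, and let $g$ be the orbit of $G$. The boundary map $\pi_2(X)\to\Z^2$ sends a sphere $\Sigma$ to $e(\Sigma)\cdot(1,q)$. Therefore
\begin{equation}
\label{eq:tq}
t_q=g^{-q}\quad\text{in }\pi_1(K_q).
\end{equation}
In particular $t_0=1$, so $\pi_1(K_0)=\pi_1(P_0)$. By the choice of $f$, this group is $\Lambda$, with $g=h$. The isomorphisms $K_q\cong K_0$ preserve $G$-orbits, so $\pi_1(K_q)=\Lambda$ and $g=h$ for every $q$. As $\Lambda$ is perfect, $H_1(K_q)=0$.

Define
$$
L_0=\LCh_{P_0},\qquad L_q=\LCl_{P_q}\quad(q\ge1).
$$
These Lagrangians satisfy (2) by Proposition~\ref{prop:twist} and Lemma~\ref{lem:formal}. Their fundamental group is $\Lambda\times\langle z\rangle$, whose centre is free abelian on $h$ and $z$. By Theorem~\ref{th:wc} and (\ref{eq:tq}),
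$$
W_{L_0}=\pm z,\qquad W_{L_q}=\pm z(1+h^{-q}).
$$
So $W_{L_0}$ has one term. For $q\ge1$, the potential $W_{L_q}$ has two terms, both central, and their ratio is the $q$th power of a primitive element of the centre. This description is preserved by every isomorphism of fundamental groups. By Proposition~\ref{prop:inv}, no two of the $L_q$ are Lagrangian isotopic.
\end{proof}

\subsection{Products of spheres}
When $K$ is simply connected, the potential of $\LCl$ cannot detect the circle action. If $B$ is not spin, however, the two families of disks have opposite signs, and Theorem~\ref{th:wc} gives
\begin{equation}
\label{eq:nonspin}
W_{\LCl}=0,\qquad D_{\LCl}=\pm S_t.
\end{equation}
We shall make $S_t$ divisible by an arbitrarily large integer.

\begin{proof}[Proof of Theorem~\ref{th:spheres}]
Let $X\to S^2$ be the non-trivial $S^2$-bundle. It is not spin, and $H_2(X)$ has a basis consisting of a fibre $\Sigma_f$ and a section $\Sigma_0$. Let $Y\to X$ be the pullback of the Hopf bundle. Then $Y$ is an $S^2$-bundle over $S^3$, so $Y\cong S^2\times S^3$. The Euler class $e$ of $Y\to X$ satisfies $e^2=0$, and $p_1(X)=0$ because $X$ has signature zero. The bundle in (\ref{eq:PhiX}) thus has $c_1=0$ and $c_2=-p_1(X)-e^2=0$. Since $X$ is a 4-manifold, it is trivial.

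Take $G=SU(2)$, so that $n=9$. For an even integer $k>0$, let $P_k\to X$ be the pullback of the bundle over $S^4$ with $c_2=k$ under a map $X\to S^4$ of degree one. We claim that $P_k$ becomes trivial on $Y$. The composition $Y\to S^4$ is null-homotopic on $S^2\vee S^3$, so up to homotopy it factors through a map $S^5\to S^4$. Every such map is homotopic to a suspension. Precomposition with it is therefore a homomorphism
$$
\Z=\pi_4(BG)\to\pi_5(BG)=\Z/2,
$$
which kills $k$. This proves the claim.

It follows that $K_k=K_{P_k}$ is diffeomorphic to $S^2\times S^3\times S^3$. Define
$$
L_0=\LCh_{P_2},\qquad L_j=\LCl_{P_{2j}}\quad(j\ge1).
$$
These satisfy (2) by Proposition~\ref{prop:twist} and Lemma~\ref{lem:formal}. The map $P_k\to X$ is an isomorphism on $H_2$ and has trivial vertical tangent bundle, so $P_k$ is not spin. Hence (\ref{eq:nonspin}) applies.

It remains to compute $S_t$ on $H_2(K_k)\cong\Z$. The Gysin sequence of $\pi\colon K_k\to P_k$ contains
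$$
H_2(P_k)\xrightarrow{\ \tau\ }H_3(K_k)\xrightarrow{\ \pi_*\ }H_3(P_k)\longrightarrow H_1(P_k)=0,
$$
where $\tau$ takes a cycle to its preimage, and $S_t=\pm\tau\circ\pi_*$. The Gysin sequence of the 3-sphere bundle $P_k\to X$ gives $H_3(P_k)=\Z/k$. So the cokernel of $\tau$ is $\Z/k$.

Identify $H_2(P_k)$ with $H_2(X)$. The kernel of $H_3(K_k)\to H_3(Y)\cong\Z$ is generated by the class $[G]$ of a fibre, which is primitive. The preimage of $\Sigma_0$ in $Y$ is a section of $Y\to S^3$, so it generates $H_3(Y)$. The preimage of $\Sigma_f$ in $Y$ projects to a circle in $S^3$, so it is null-homologous. It follows that $\tau(\Sigma_0)$ and $[G]$ form a basis of $H_3(K_k)$, and that $\tau(\Sigma_f)$ is a multiple of $[G]$. Comparing with the cokernel, we find
$$
\tau(\Sigma_f)=\pm k[G].
$$
A generator of $H_2(K_k)$ projects to $\Sigma_f$, so $S_t$ takes it to $\pm k[G]$.

Thus, for $j\ge1$, the operator $D_{L_j}$ sends a generator of $H_2(L_j)\cong\Z$ to $2j$ times a primitive class of $H_3(L_j)$. Moreover $W_{L_j}=0$, whereas $W_{L_0}=\pm z$. By Proposition~\ref{prop:inv}, no two of the $L_j$ are Lagrangian isotopic.
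\end{proof}

\end{document}
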